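\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newcommand\abs[1]{\lvert #1\rvert}
\newtheorem{THM}{Theorem}[section]
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{PROP}[THM]{Proposition}
\newtheorem{COR}[THM]{Corollary}
\newcommand\rank{\operatorname{rank}}
\newcommand\rw{\operatorname{rw}}
\newcommand\pivot{\wedge}
\newcommand\F{\mathbb F_2}
\newcommand\E{\mathbb E}

\begin{document}
\title[A polynomial grid theorem in vertex-minor-closed classes]{The Grid Theorem for Vertex-minors is Polynomial in Every Proper Vertex-minor-closed Class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is an absolute constant $c$ such that, for every graph $F$ and every circle graph $H$, each graph with no vertex-minor isomorphic to $F$ or $H$ has rank-width at most $\max(2^{\abs{V(F)}},\abs{V(H)})^c$. So the grid theorem for vertex-minors holds with a polynomial bound in every proper vertex-minor-closed class, and the degree of the polynomial does not depend on the class. It also follows that excluding a circle graph on $h$ vertices bounds rank-width by $2^{O(h)}$. In addition, we show that replacing this by $2^{o(h)}$ would give a subexponential bound on vertex-minor Ramsey numbers.
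\end{abstract}

\maketitle

\section{Introduction}

Rank-width, defined by Oum and Seymour~\cite{OS}, plays the role for vertex-minors that tree-width plays for minors. Kwon and Oum~\cite{KO} showed that small rank-width is explained by small tree-width with only a linear loss: a graph of rank-width $k$ can be obtained by pivots and deletions from a graph of tree-width at most $2k$. We ask how efficiently \emph{large} rank-width can be explained.

For tree-width the answer is known. The grid theorem of Robertson and Seymour~\cite{RS} says that excluding a planar minor bounds tree-width. Demaine and Hajiaghayi~\cite{DH} proved that a grid minor of side linear in the tree-width exists in each proper minor-closed class, and Chekuri and Chuzhoy~\cite{CC} proved a polynomial bound for all graphs. For rank-width, Geelen, Kwon, McCarty and Wollan~\cite{GKMW} proved that excluding a circle graph as a vertex-minor bounds rank-width. Their proof iterates Ramsey's theorem, and the resulting bound is very large.

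Our main result is that a graph with no vertex-minor isomorphic to a graph $F$ or to a circle graph $H$ has rank-width at most $\max(2^{\abs{V(F)}},\abs{V(H)})^c$, where $c$ is an absolute constant. In other words, a graph of rank-width greater than $k^c$ contains as vertex-minors either all circle graphs on $k$ vertices or all graphs on at most $\log_2 k$ vertices. The proof does not use the theorem of~\cite{GKMW}, and so it also gives a new proof of that theorem.

As corollaries, we obtain a polynomial grid theorem in every proper vertex-minor-closed class, and the bound $2^{O(\abs{V(H)})}$ when only $H$ is excluded. We do not obtain a polynomial bound when only $H$ is excluded. Such a bound, even for edgeless $H$, would prove the conjecture of Ascoli, Frederickson, Frederickson, McFarland and Post~\cite{AFFMP} that vertex-minor Ramsey numbers are polynomial; the upper bound they prove is exponential. Table~\ref{table} lists our results.

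\begin{table}
\begin{center}
\begin{tabular}{|c c c|}
\hline
Excluded vertex-minors & & Conclusion\\
\hline
a graph on $h$ vertices and & $\Rightarrow$ & rank-width $\le\max(2^h,k)^{c}$\\
a circle graph on $k$ vertices & & \\
\hline
a circle graph on $h$ vertices & $\Rightarrow$ & rank-width $\le 2^{ch}$\\
\hline
a graph on $h$ vertices & $\Rightarrow$ & at most $\max(2^h,\abs X)^d$ distinct\\
& & neighborhoods on each set $X$\\
\hline
\end{tabular}
\end{center}
\caption{The results. The constants $c$ and $d$ are absolute.}\label{table}
\end{table}

To prove the main theorem, we first use the theorem of Gowers, Green, Manners and Tao~\cite{GGMT} on Marton's conjecture to bound the number of neighborhoods on a vertex set. This is the only use of $F$. We then pass to an expander for the cut-rank function, build in it a representation of the cycle matroid of a complete graph, and extract $H$ by linear algebra.

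Section~\ref{sec:prelim} collects definitions and known results. In Section~\ref{sec:traces}, we bound the number of neighborhoods. Section~\ref{sec:main} contains the proof of the main theorem, and Section~\ref{sec:cor} contains its consequences.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite, and they are simple unless called multigraphs. Matrices are over $\F$ unless stated otherwise, and $\log$ has base $2$. We write $A=A(G)$ for the adjacency matrix of $G$, $M[X,Y]$ for a submatrix of $M$, and $M[X]=M[X,X]$. The open and closed neighborhoods of a vertex or a vertex set are denoted by $N(\cdot)$ and $N[\cdot]$.

\subsection*{Vertex-minors.}
The \emph{local complementation} $G*v$ complements the subgraph induced on $N(v)$. For an edge $uv$, let $G\pivot uv=G*u*v*u$. Two graphs are \emph{locally equivalent} if local complementations turn one into the other. A \emph{vertex-minor} of $G$ is an induced subgraph of a graph locally equivalent to $G$; its vertices keep their names. We say that $G$ \emph{contains} $H$ if some vertex-minor of $G$ is isomorphic to $H$.

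The three \emph{reductions} of $G$ at $v$ are $G\setminus v$, $G*v\setminus v$ and $G\pivot uv\setminus v$, where $u$ is a neighbor of $v$. The third does not depend on $u$ up to local equivalence, and it is defined as $G\setminus v$ if $v$ is isolated.

\begin{LEM}[Bouchet~\cite{Bouchet}; see also \cite{GO}]\label{lem:three}
If $G$ and $G'$ are locally equivalent, then the reductions of $G'$ at $v$ are, in some order, locally equivalent to the reductions of $G$ at $v$.
\end{LEM}

\subsection*{Pivoting matrices.}
A symmetric matrix $M$ \emph{represents} $G$ if it agrees with $A(G)$ off the diagonal. If $M[U]$ is nonsingular and $W$ is the complement of $U$, then
\[
M*U=\begin{pmatrix}M[U]^{-1}&M[U]^{-1}M[U,W]\\ M[W,U]M[U]^{-1}&M[W]+M[W,U]M[U]^{-1}M[U,W]\end{pmatrix}.
\]
The following standard lemma extends the description of pivot-minors in \cite[Section 2]{KO} to arbitrary diagonals.

\begin{LEM}\label{lem:pivot}
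If $M$ represents $G$ and $M[U]$ is nonsingular, then $M*U$ represents a graph obtained from $G$ by local complementations at vertices of $U$.
\end{LEM}
\begin{proof}
Suppose that $U\ne\emptyset$. If $M_{vv}=1$ for some $v\in U$, let $U_0=\{v\}$. Otherwise let $U_0=\{u,v\}$ for an edge $uv$ of $G[U]$. Then $M*U_0$ represents $G*v$ or $G\pivot uv$, respectively. Since $M*U=(M*U_0)*(U\setminus U_0)$, the lemma follows by induction.
\end{proof}

\subsection*{Rank-width and connectivity.}
The \emph{cut-rank} $\rho_G(S)=\rank A[S,V(G)\setminus S]$ is symmetric, submodular and invariant under local complementation~\cite{Oum}. A \emph{rank-decomposition} of $G$ is a tree with all degrees $1$ or $3$ whose leaves are the vertices of $G$. Each edge of the tree partitions $V(G)$, and the \emph{width} of the tree is the largest cut-rank of these partitions. The \emph{rank-width} $\rw(G)$ is the least width of a rank-decomposition, or $0$ if $\abs{V(G)}\le1$.

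A subset $S$ of $Y$ is \emph{balanced} if $\abs Y/3\le\abs S\le2\abs Y/3$. If $Y\subseteq V(G)$ and $\abs Y\ge2$, then every rank-decomposition has an edge that divides $Y$ into balanced parts. Joining two rank-decompositions by an edge shows that
\begin{equation}\label{eq:join}
\rw(G)\le\max(\rw(G[S]),\rw(G\setminus S))+\rho_G(S).
\end{equation}
A graph on $n$ vertices is a \emph{$\phi$-expander} if $\rho(S)\ge\phi\abs S$ whenever $\abs S\le n/2$.

For disjoint sets $S,T$, let $\kappa_G(S,T)$ be the minimum of $\rho_G(Z)$ over $S\subseteq Z\subseteq V(G)\setminus T$. Deleting one vertex, which may belong to $S\cup T$, lowers $\kappa$ by at most one. A set $X$ is \emph{well-linked} if $\kappa_G(S,X\setminus S)\ge\min(\abs S,\abs{X\setminus S})$ for all $S\subseteq X$.

\begin{THM}[Oum and Seymour~\cite{OS}]\label{thm:linked}
A graph of rank-width greater than $w$ has a well-linked set of size $w$.
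\end{THM}

\begin{THM}[Oum~\cite{Oum}; see {\cite[Section 4]{GKMW}}]\label{thm:menger}
If $v\notin S\cup T$, then deleting $v$ from $G$ or from $G*v$ preserves $\kappa(S,T)$. Hence local complementations at vertices outside $S\cup T$ give a graph $G'$ with $\rank A(G')[S,T]=\kappa_G(S,T)$.
\end{THM}

\subsection*{Circle graphs and fundamental graphs.}
A \emph{circle graph} is an intersection graph of chords of a circle. The \emph{fundamental graph} of a multigraph $\Gamma$ with respect to a maximal forest $T$ has vertex set $E(\Gamma)$, and it joins each $e\notin T$ to the other edges of the fundamental cycle of $e$.

\begin{LEM}\label{lem:planar}
For every circle graph $H$ on at most $k$ vertices, there is a $3$-connected cubic plane graph $\Gamma$ with $O(k^2)$ edges such that every fundamental graph of every subdivision of $\Gamma$ contains $H$.
\end{LEM}
\begin{proof}
Every circle graph is a vertex-minor of a bipartite circle graph~\cite{BT}, and Hahn, McCarty, Poulsen Nautrup and Claudet~\cite{HMPC} showed that $O(k^2)$ vertices suffice. By de Fraysseix~\cite{dF}, a bipartite circle graph is a fundamental graph of a planar multigraph $\Gamma_0$. Discard the isolated vertices of $\Gamma_0$, subdivide each edge twice, extend the result to a simple triangulation on at least four vertices, and replace each vertex by a cycle. This gives a $3$-connected cubic plane graph $\Gamma$ with $O(k^2)$ edges that has $\Gamma_0$ as a minor. Minors of binary matroids correspond to pivot-minors of their fundamental graphs~\cite{Oum}, and the lemma follows.
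\end{proof}

\subsection*{Traces.}
The \emph{trace} of a vertex $v\notin X$ on $X$ is the vector $t(v)=A[X,\{v\}]$. The \emph{traces of $X$} are the distinct vectors of this form. The last assertion of the next lemma appears in the proof of the Disentangling Lemma of~\cite{GKMW}.

\begin{LEM}\label{lem:twin}
Let $u,u'\notin X$ be distinct vertices with the same trace on $X$, and let $D=(N(u)\Delta N(u'))\setminus\{u,u'\}$. Let $G'=G\pivot uu'$ if $uu'$ is an edge, and let $G'=G*u*u'$ otherwise. Then $G$ and $G'$ agree outside $D\cup\{u,u'\}$, and each $v\in D$ has trace $t(v)+t(u)$ in $G'$. In particular, $G[X]$ is a vertex-minor of at least two of the reductions of $G$ at $u$.
\end{LEM}
\begin{proof}
For distinct $v,z\notin\{u,u'\}$, the entry $A_{vz}$ changes by $A_{uv}A_{u'z}+A_{u'v}A_{uz}$ in the first case and by $A_{uv}A_{uz}+A_{u'v}A_{u'z}$ in the second. If $z\notin D$, then both expressions equal $(A_{uv}+A_{u'v})A_{uz}$. As $X\cap D=\emptyset$, the first two assertions follow. The last follows from $G[X]=G'[X]$.
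\end{proof}

\section{Graphs with an excluded vertex-minor have few traces}\label{sec:traces}

In this section we prove the following theorem. Throughout, $F$ is a graph on $h\ge1$ vertices.

\begin{THM}\label{thm:traces}
There is an absolute integer $d\ge1$ such that, if $G$ does not contain $F$, then every $X\subseteq V(G)$ has at most $\max(2^h,\abs X)^d$ traces.
\end{THM}

We need the following result. It is obtained by applying the Balog--Szemer\'edi--Gowers theorem \cite[Section 2.5]{TV} and then the polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao~\cite{GGMT}.

\begin{THM}\label{thm:pfr}
There is a constant $c_0\ge1$ with the following property. Let $0<\eta\le1/2$, and let $T$ be a nonempty subset of $\F^n$ having at least $\eta\abs T^3$ ordered quadruples with sum zero. Then some affine subspace $W$ satisfies $\abs W\le\abs T$ and $\abs{T\cap W}\ge\eta^{c_0}\abs T$.
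\end{THM}

\subsection{Traces have little additive structure.}
The first lemma compares two random sequences of local complementations, an idea used for random graphs in~\cite{AFFMP}.

\begin{LEM}\label{lem:dense}
If a set $X$ of $p\ge400h$ vertices of $G$ has at least $2^{0.99p}$ traces, then $G$ contains $F$.
\end{LEM}
\begin{proof}
Let $Y$ be a set of $N\ge2^{0.99p}$ vertices with distinct traces. For each $U\subseteq X$, choose a diagonal matrix $D_U$ such that $A[U]+D_U$ is nonsingular; its entries can be chosen one at a time to make all leading principal minors nonzero. Let $C_U$ be the inverse, extended by zeros to an $X\times X$ matrix. Define a real symmetric $Y\times Y$ matrix by
\[
(S_U)_{uv}=(-1)^{A_{uv}+t(u)^TC_Ut(v)}.
\]
By Lemma~\ref{lem:pivot}, the off-diagonal entries $-1$ of $S_U$ are the edges of a vertex-minor $G_U$ of $G$.

Let $U,U'\subseteq X$ and $a,b\in\F^X$ be independent and uniformly random, and put $f(a,b)=\E_U(-1)^{a^TC_Ub}$. For fixed $U$ and $U'$, the vector $C_Ub$ is uniform among the vectors supported on $U$, and $C_{U'}b$ is supported on $U'$. Therefore
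\[
\E f(a,b)^2=\Pr(C_Ub=C_{U'}b)\le\E\,2^{-\abs{U\setminus U'}}=(7/8)^p.
\]
The term of $\operatorname{tr}S_U^4$ indexed by $u,v,u',v'$ equals $(-1)^{a^TC_Ub}$ times a sign independent of $U$, where $a=t(u)+t(u')$ and $b=t(v)+t(v')$. Each pair $(a,b)$ arises at most $N^2$ times. Hence
\[
\E\operatorname{tr}S_U^4\le N^2\sum_{a,b}\abs{f(a,b)}\le N^24^p(7/8)^{p/2}\le2^{-p/16}N^4.
\]
Fix $U$ such that the operator norm of $S=S_U$ satisfies $\|S\|^2\le2^{-p/32}N^2$.

We embed $F$ greedily as an induced subgraph of $G_U$. Give the vertices of $F$ disjoint candidate sets of size at least $N/(2h)$, and put $\sigma=4^{-h}N/(2h)$. If $\abs W\ge\sigma$, then $\|S1_W\|^2\le\|S\|^2\abs W$. So all but at most $4\|S\|^2/\sigma$ vertices outside $W$ have at least $\abs W/4$ neighbors and at least $\abs W/4$ non-neighbors in $W$. Since $p\ge400h$, we have $4h\|S\|^2/\sigma<\sigma$. At each step we can therefore choose a candidate for the next vertex that leaves at least a quarter of each remaining candidate set available. These sets always have size at least $\sigma$.
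\end{proof}

\begin{LEM}\label{lem:triples}
There are absolute constants $0<\theta<1$ and $c_1$ with the following property. Suppose that $G$ does not contain $F$, and let $T$ be a set of at least $2^{c_1h}$ traces of $X$. Then every vector is the sum of at most $\abs T^{2-\theta}$ ordered triples from $T$.
\end{LEM}
\begin{proof}
Let $\theta=1/(200c_0)$ and $c_1=\max(500,1/\theta)$. If the conclusion fails, then by the Cauchy--Schwarz inequality, $T$ has at least $\abs T^{3-2\theta}$ quadruples with sum zero. Theorem~\ref{thm:pfr} gives an affine subspace $W$ with $\abs{T\cap W}\ge\abs T^{0.99}\ge\abs W^{0.99}$. Its dimension $p$ is at least $400h$. Some $p$ coordinates distinguish all points of $W$, and Lemma~\ref{lem:dense} applied to these coordinates gives a contradiction.
\end{proof}

\subsection{A vertex can be removed while few traces are lost.}

\begin{LEM}\label{lem:remove}
There is an absolute constant $c_2\ge1$ with the following property. Suppose that $G$ does not contain $F$, that $x\in X$, and that $X$ has at least $N$ traces, where $N\ge2^{c_2h}$ is an integer. Then $G$ has a vertex-minor in which $X\setminus\{x\}$ has at least $N-N^{1-\theta/3}$ traces.
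\end{LEM}
\begin{proof}
We maintain a symmetric matrix $M$ representing a vertex-minor on $X\cup Y$, such that the vectors $t(v)=M[X,\{v\}]$ for $v\in Y$ are distinct. Initially $\abs Y=N$. We also write $t(x)=M[X,\{x\}]$, and $e$ denotes the unit vector at $x$. Put $\tau=N^{1-\theta/2}$. We will remove only $O(\tau\log N)$ vertices from $Y$. This is at most $\min(N/2,N^{1-\theta/3})$ when $c_2$ is large, and so Lemma~\ref{lem:triples} applies throughout.

A pair $\{u,v\}$ of distinct vertices of $Y$ is an \emph{$e$-pair} if $t(u)+t(v)=e$, and an \emph{$x$-pair} if $t(u)+t(v)=t(x)$. The pairs of each kind form a matching. A vertex $y\in Y$ \emph{kills} an $e$-pair $\{u,v\}$ if $M_{yu}+M_{yv}=1$, and it \emph{kills} an $x$-pair $\{u,v\}$ if $M_{yu}+M_{yv}+M_{yx}=1$.

Call $y\in Y$ \emph{good} if, for each $z\in\{0,e,t(x)\}$, at most $\tau$ ordered pairs $(u,v)\in Y^2$ satisfy $t(u)+t(v)=z+t(y)$. By Lemma~\ref{lem:triples}, at most $3\tau$ vertices are not good. To \emph{eliminate} a good vertex $y$, replace each $M_{uv}$ by $M_{uv}+M_{uy}M_{yv}$, and then delete $y$ and one vertex from each of those at most $3\tau$ pairs. The new matrix represents a vertex-minor, and each $t(v)$, including $t(x)$, is replaced by $t(v)+M_{yv}t(y)$. Because of the deletions, the vectors $t(v)$ for $v\in Y$ are still distinct. For the same reason, every $e$-pair or $x$-pair of the new matrix was a pair of the same kind before and was not killed by $y$.

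For an $e$-pair $\{u,v\}$ and an $x$-pair $\{u',v'\}$, symmetry gives
\[
\sum_{y\in\{u',v'\}}(M_{yu}+M_{yv})+\sum_{y\in\{u,v\}}(M_{yu'}+M_{yv'}+M_{yx})=M_{ux}+M_{vx}=1.
\]
So an end of one of the two pairs kills the other pair. By averaging, for one of the two kinds, a random end of a random pair of that kind kills on average at least $1/4$ of the pairs of the other kind. Thus at least $1/7$ of these ends kill at least $1/8$ of those pairs. If there are at least $11\tau$ pairs of each kind, then one such end is good, since $22\tau/7>3\tau$. Eliminating it multiplies the product of the two numbers of pairs by at most $7/8$. After $O(\log N)$ eliminations, there are fewer than $11\tau$ pairs of some kind.

If there are fewer than $11\tau$ $e$-pairs, delete $x$ and one vertex of each $e$-pair. The remaining traces are distinct, as required.

Otherwise there are fewer than $11\tau$ $x$-pairs. Each $e$-pair includes a neighbor of $x$, so $x$ has a good neighbor. By eliminating it if necessary, we may assume that $M_{xx}=1$. Now locally complement at $x$ and delete $x$. The new trace of $v$ is $t(v)+M_{xv}t(x)$, with its zero coordinate at $x$ omitted. Two such vectors are equal only for an $x$-pair, and we delete one vertex of each $x$-pair.
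\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:traces}]
Suppose that $X$ has $N$ traces, where $N>2^{c_2h+1}$ and $N>(2\abs X)^{3/\theta}$. Apply Lemma~\ref{lem:remove} to the vertices of $X$ in turn. We lose at most $\abs XN^{1-\theta/3}<N/2$ traces in total. Then the empty set has more than one trace, which is impossible. So any integer $d\ge\max(c_2+1,6/\theta)$ works.
\end{proof}

\section{Circle graphs in graphs of large rank-width}\label{sec:main}

We now turn to the main theorem.

\begin{THM}\label{thm:main}
There is an absolute constant $c$ such that, for every graph $F$ on $h\ge1$ vertices and every circle graph $H$, each graph that contains neither $F$ nor $H$ has rank-width at most $\max(2^h,\abs{V(H)})^c$.
\end{THM}

Fix $d$ as in Theorem~\ref{thm:traces}. For $k\ge2$, a graph is \emph{$k$-tame} if, in each of its vertex-minors, every set $X$ has at most $\max(k,\abs X)^d$ traces. This property passes to vertex-minors and to larger values of $k$.

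A \emph{$K_m$-pattern} is a graph whose vertex set is the disjoint union of an independent set $X$ and the set $E(K_m)$, such that the null space of $A[X,E(K_m)]$ is the cycle space of $K_m$. There is no condition on the subgraph induced on $E(K_m)$. We will find first an expander, then a $K_m$-pattern, and finally $H$.

\subsection{A tame graph of large rank-width contains an expander.}
The next lemma is Razborov's argument on submodular complexity measures~\cite{Razborov}. The \emph{atoms} of sets $A_1,\dots,A_s\subseteq X$ are the parts of the partition of $X$ that they generate.

\begin{LEM}\label{lem:razborov}
Let $\rho$ be the cut-rank function of a graph on $X$. If $S$ is a union of atoms of $A_1,\dots,A_s$, then $\rho(S)\le2\sum_i\rho(A_i)$.
\end{LEM}
\begin{proof}
Let $R_j$ be a uniformly random union of atoms of $A_1,\dots,A_j$, so that $\rho(R_0)=0$. If $R,R'$ are independent copies of $R_{j-1}$, then $(R\cap A_j)\cup(R'\setminus A_j)$ is distributed as $R_j$. The complement of $R'\setminus A_j$ is distributed as $R\cup A_j$. Therefore
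\[
\E\rho(R_j)\le\E\bigl(\rho(R\cap A_j)+\rho(R\cup A_j)\bigr)\le\E\rho(R_{j-1})+\rho(A_j).
\]
Finally, $R''=R_s\Delta S$ is distributed as $R_s$. By symmetry and submodularity,
\[
\rho(S)\le\rho(R_s\setminus R'')+\rho(R''\setminus R_s)\le\rho(R_s)+\rho(R''),
\]
and we take expectations.
\end{proof}

We use this to adapt the cut-matching game \cite{KRV,KKOV} to cut-rank. The game is also an ingredient of~\cite{CC}.

\begin{LEM}\label{lem:game}
Let $X$ be a well-linked set of $w\ge2$ vertices of $G$, and let $\ell=\lceil\log w\rceil$. There are at most $3\ell$ vertex-minors of $G$ on $X$ such that every balanced subset of $X$ has cut-rank greater than $w/(48\ell)$ in one of them.
\end{LEM}
\begin{proof}
Suppose not. Using Theorem~\ref{thm:menger}, we can choose in turn balanced sets $A_1,\dots,A_{3\ell+1}$ and vertex-minors $H_1,\dots,H_{3\ell+1}$ on $X$ with
\[
\rho_{H_i}(A_i)\ge w/3\quad\text{and}\quad\rho_{H_i}(A_j)\le w/(48\ell)\quad\text{for }i<j.
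\]
If $S$ is a union of atoms of the sets $A_j$ with $j>i$, then $\rho_{H_i}(S)\le w/6$ by Lemma~\ref{lem:razborov}. Hence $\abs{A_i\Delta S}\ge w/6$.

Let $x$ be uniform in $X$, and let $\xi_i$ be the indicator of $x\in A_i$. We have shown that every prediction of $\xi_i$ from $(\xi_j)_{j>i}$ fails with probability at least $1/6$. The binary entropy of $q$ is at least $2\min(q,1-q)$, so the conditional entropy of $\xi_i$ given $(\xi_j)_{j>i}$ is at least $1/3$. The joint entropy of the $\xi_i$ then exceeds $\ell\ge\log w$, a contradiction.
\end{proof}

\begin{LEM}\label{lem:kernel}
Let $K\ge1$ and $s\ge1$, and let $H_1,\dots,H_s$ be vertex-minors of $G$ on a set $X$ of $w$ vertices. Suppose that in every vertex-minor of $G$, every set $Z$ with $w\le\abs Z\le3Kw$ has at most $K\abs Z$ traces. Then some vertex-minor of $G$ with at most $6s^2K^2w$ vertices has all of $H_1,\dots,H_s$ as vertex-minors.
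\end{LEM}
\begin{proof}
Lemmas~\ref{lem:three} and~\ref{lem:twin} give the following fact. Let $J$ be a vertex-minor of $G$, and let $J'$ be a vertex-minor of $J$ on a set $Z$ with $w\le\abs Z\le3Kw$. Then for all but at most $K\abs Z$ vertices $v$ of $J$ outside $Z$, at least two reductions of $J$ at $v$ have $J'$ as a vertex-minor.

Let $G'$ be a smallest vertex-minor of $G$ having all $H_i$ as vertex-minors. For each ordered pair $(i,j)$, let $G_{ij}$ be a smallest vertex-minor of $G'$ having both $H_i$ and $H_j$ as vertex-minors. Then $G_{ij}$ has at most $w+2Kw\le3Kw$ vertices. Otherwise, at some vertex, two reductions would retain $H_i$ and two would retain $H_j$, and so one would retain both.

Apply the fact to $G'$ and $G_{ij}$. At all but $(K+1)3Kw\le6K^2w$ vertices of $G'$, two reductions retain both $H_i$ and $H_j$. If $G'$ has more than $6s^2K^2w$ vertices, then some vertex $v$ has this property for all $(i,j)$. By minimality, the first reduction at $v$ loses some $H_i$ and the second loses some $H_j$. This is a contradiction.
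\end{proof}

\begin{PROP}\label{prop:expander}
For every $0<\delta<1$ there is an integer $c_3$ with the following property. For every integer $k\ge2$, each $k$-tame graph $G$ of rank-width greater than $k^{c_3}$ has a vertex-minor on $n\ge k$ vertices that is an $n^{-\delta}$-expander.
\end{PROP}
\begin{proof}
Put $w=k^{c_3}$, $\ell=\lceil\log w\rceil$, $K=\lceil w^{\delta/10}\rceil$ and $r_0=\lfloor K^{1/(2d)}\rfloor$. We take $c_3$ so large that $r_0\ge k^2$ and that $r_0$ and $w$ are large enough for the estimates below. We first find a vertex-minor $G'$ on $n'\ge r_0$ vertices with
\begin{equation}\label{eq:near}
\rw(G')\ge(n')^{1-\delta/3}.
\end{equation}

Suppose that the hypothesis on traces in Lemma~\ref{lem:kernel} holds. Apply that lemma to the vertex-minors given by Theorem~\ref{thm:linked} and Lemma~\ref{lem:game}. We obtain $G'$ with $w\le n'\le54\ell^2K^2w$. Every cut of $G'$ that divides the well-linked set into balanced parts has cut-rank greater than $w/(48\ell)$. So $\rw(G')>w/(48\ell)$, and \eqref{eq:near} holds.

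Otherwise, in some vertex-minor $J$, a set $Z$ of size $z\in[w,3Kw]$ has $Kz\le w^2$ distinct nonzero traces. Fix a vertex for each of them, and choose a set $Y$ of $3\ell z$ of these vertices uniformly at random. For $Y'\subseteq Y$, let $r(Y')$ be the rank of its traces on $Z$.

A subspace of dimension $r\le r_0$ is mapped injectively to some $r$ coordinates. By tameness it includes at most $r_0^d\le\sqrt K$ traces. The probability that, for some $1\le r\le r_0$, an $r$-dimensional subspace spanned by these traces includes $\ell r$ chosen ones is at most
\[
\sum_{r\ge1}w^{2r}\bigl(\sqrt K\cdot3\ell/K\bigr)^{\ell r}<1.
\]
So we can fix $Y$ such that $r(Y')\ge\abs{Y'}/\ell$ whenever $\abs{Y'}\le r_0$.

We claim that some $Y'\subseteq Y$ with $\abs{Y'}>r_0$ has no partition into balanced parts $Y_1,Y_2$ with
\[
r(Y_1)+r(Y_2)\le r(Y')+\abs{Y'}/(12\ell^2).
\]
If not, partition $Y$ recursively in this way until all parts have size at most $r_0$. There are at most $4\ell$ levels. So the ranks of the final parts sum to at most $z+4\ell\abs Y/(12\ell^2)=2z$. But they sum to at least $\abs Y/\ell=3z$. This proves the claim.

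Choose $Z'\subseteq Z$ indexing a row basis of $A(J)[Z,Y']$, and let $G'=J[Y'\cup Z']$. Then $r_0<n'\le2\abs{Y'}$. If a cut of $G'$ has cut-rank $q$ and sides $Y_i\cup Z_i$ for $i=1,2$, then $r(Y_i)\le\abs{Z_i}+q$. Hence $r(Y_1)+r(Y_2)\le r(Y')+2q$. It follows that $\rw(G')\ge n'/(48\ell^2)$, and \eqref{eq:near} holds again.

Finally, put $\phi=(n')^{-\delta/3}/2$, and choose an induced subgraph $G''$ of $G'$ maximizing $\rw(G'')-\phi\abs{V(G'')}$. By \eqref{eq:join}, it is a $\phi$-expander. Its number $n$ of vertices satisfies $n\ge\rw(G'')\ge\phi n'\ge\sqrt{n'}\ge k$. Hence $\phi\ge n^{-\delta}$.
\end{proof}

\subsection{A tame expander contains a large pattern.}
We begin with the usual $\varepsilon$-net argument.

\begin{LEM}\label{lem:net}
Let $J$ be a $k$-tame graph on at most $n$ vertices, where $n\ge2$. Let $Y\subseteq V(J)$, $s>0$ and $r\ge\max(k,\abs Y+(2n/s)\ln n+1)$. Then $V(J)$ has a partition into at most $2r^d$ classes such that any two vertices $u,v$ in one class have the same neighbors in $Y$ and satisfy $\abs{N(u)\Delta N(v)}<s$.
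\end{LEM}
\begin{proof}
A random sample $Z$ of $\lceil(2n/s)\ln n\rceil$ vertices misses a given set of size at least $s$ with probability at most $n^{-2}$. So we can choose $Z$ meeting every set $N(u)\Delta N(v)$ of size at least $s$. Put each vertex of $Y\cup Z$ in its own class, and classify the others by their traces on $Y\cup Z$.
\end{proof}

For the rest of this subsection, let $\delta=1/(50d^2)$, let $n$ be larger than a suitable absolute constant, and put
\[
\phi=n^{-\delta},\qquad a=n^{1-4\delta},\qquad b=n^{1-15d\delta}.
\]
Let $G$ be a $k$-tame $\phi$-expander on $n$ vertices, where $k\le n^\delta$. These properties are invariant under local complementation.

\begin{LEM}\label{lem:medium}
Let $B\subseteq V(G)$ satisfy $\abs{V(G)\setminus B}\le\phi n/24$. Then some graph locally equivalent to $G[B]$ has a vertex whose degree lies in $[b,a]$.
\end{LEM}
\begin{proof}
Suppose not. In a graph locally equivalent to $G[B]$, call a vertex \emph{small} if its degree is less than $b$, and \emph{large} otherwise. Every vertex of degree at most $a$ is then small. By local complementations at vertices of $B$, we may assume that $J=G[B]$ has as many small vertices as possible. Neighborhoods below are taken in $J$.

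We claim that there are at most $\phi n/20$ large vertices. Suppose otherwise. Lemma~\ref{lem:net}, with $s=a/4$ and $r=n^{5\delta}$, gives a set $Y$ of at least $n^{1-7d\delta}$ large vertices whose neighborhoods pairwise differ in fewer than $a/4$ vertices. The degrees of the small vertices sum to at most $bn$. So some $u\in Y$ has at most $bn/\abs Y$ small neighbors.

Each vertex of $Y$ is adjacent to more than $3/4$ of $N(u)$. Hence more than half of the vertices of $N(u)$ are adjacent to at least half of $Y$. Since $\abs{N(u)}>a$, one of them, say $v$, has at most $2bn/a$ small neighbors.

Let $y\in(Y\cap N(v))\setminus\{u\}$. If $y$ is adjacent to $u$, then its degree in $J*u$ is at most $a/4+2$. If not, then the same bound holds in $J\pivot uv$. In either case $y$ becomes small. So one of these two operations makes at least $\abs Y/4-1$ large vertices small. A small vertex outside $N(u)\cup N(v)$ keeps its neighborhood. The number of small vertices that become large is therefore at most
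\[
bn/\abs Y+2bn/a\le3n^{1-8d\delta}<\abs Y/4-1.
\]
This contradicts the choice of $J$ and proves the claim.

Let $S$ be the set of small vertices, so that $\abs{V(G)\setminus S}\le\phi n/10$. If $\abs Z\le\phi n/5$, then $G\setminus Z$ has a component with more than $n/2$ vertices. Otherwise some union of its components would have between $n/4$ and $n/2$ vertices and cut-rank at most $\abs Z<\phi n/4$.

We now use the path argument of Gy\'arf\'as~\cite{Gyarfas}. Let $W_0$ be the component of $J[S]$ with more than $n/2$ vertices, and choose $p_1\in W_0$. Given $p_1,\dots,p_i$ with $\abs{N[\{p_1,\dots,p_i\}]}<a/2$, let $W_i$ be the component of $J[S]\setminus N[\{p_1,\dots,p_i\}]$ with more than $n/2$ vertices. Then $W_i\subsetneq W_{i-1}$, because $p_i$ belongs to $W_{i-1}$ or has a neighbor in it. Choose $p_{i+1}\in W_{i-1}\setminus W_i$ with a neighbor in $W_i$. This vertex is adjacent to $p_i$ and to no earlier $p_j$. The process ends with an induced path $P$ of small vertices such that $a/2\le\abs{N[P]}\le a$.

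The neighborhoods of the internal vertices of $P$ cover all but at most $2b+2$ vertices of $N[P]$. Dividing the internal vertices by parity, we find a subpath $q_1q_2\cdots q_{2r+1}$ such that $I=\{q_2,q_4,\dots,q_{2r}\}$ satisfies $\abs{N(I)}\ge a/5$.

Let $U=\{q_2,\dots,q_{2r+1}\}$. Choose $\gamma\in\F^U$ with $\gamma_{2i+1}=1$ and with the entries $\gamma_{2i}$ independent and uniform. Let $M$ represent $J$, with diagonal entry $\gamma_{2i}+\gamma_{2i+2}$ at $q_{2i+1}$ for $1\le i\le r$ and zero elsewhere; here $\gamma_{2r+2}=0$. The matrix $M[U]$ is nonsingular, because $M[I]=0$ and $M[I,U\setminus I]$ is triangular with ones on its diagonal. Moreover $M[U]\gamma=M[U,\{q_1\}]$.

By Lemma~\ref{lem:pivot}, $M*U$ represents a graph locally equivalent to $J$. In it, $q_1$ is adjacent to $q_3,q_5,\dots,q_{2r+1}$, and it is adjacent to a vertex $z\notin U\cup\{q_1\}$ exactly when
\[
M_{q_1z}+\sum_{i=2}^{2r+1}\gamma_iM_{q_iz}=1.
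\]
This has probability $1/2$ if $z\in N(I)$. So for some $\gamma$, the degree of $q_1$ is at least $(a/5-1)/2\ge b$. All its neighbors lie in the original set $N[P]$, so its degree is at most $a$. This is a contradiction.
\end{proof}

\begin{LEM}\label{lem:sources}
Let $2\le m\le n^\delta$. Then $G$ has a vertex-minor $J$ whose vertex set is partitioned into $X,B,C_1,\dots,C_m$ such that
\begin{enumerate}
\item $X$ is independent and has no neighbors in $B$;
\item all vertices of $C_i$ have the same trace $y_i$ on $X$, and $y_1,\dots,y_m$ are linearly independent;
\item $\kappa_{J[B\cup C_i\cup C_j]}(C_i,C_j)\ge n^{1-22d\delta}$ for all $i\ne j$.
\end{enumerate}
\end{LEM}
\begin{proof}
Start with $B_0=V(G)$. Given $B_{i-1}$, apply Lemma~\ref{lem:medium} and perform the local complementations in $G$. We obtain $x_i\in B_{i-1}$ such that $N_i=N(x_i)\cap B_{i-1}$ has size in $[b,a]$. Let $B_i=B_{i-1}\setminus(N_i\cup\{x_i\})$. Since $x_i$ has no neighbors in $B_i$, later steps do not change its neighborhood. Stop at the first index $p$ for which $R=V(G)\setminus B_p$ has at least $2ma/\phi$ vertices. Then $\abs R\le4n^{1-2\delta}\le\phi n/24$, so all uses of Lemma~\ref{lem:medium} were valid. Also $p\le n/b$, and $\{x_1,\dots,x_p\}$ is independent.

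Choose a maximal set $L\subseteq B_p$ with $\abs L\le2n/3$ and $\rho_{G[B_p]}(L)\le\phi\abs L/4$, and let $B=B_p\setminus L$. From
\[
\phi\abs L/2\le\rho_G(L)\le\phi\abs L/4+\abs R
\]
we get $\abs L\le4\abs R/\phi\le n/6$. If $S\subseteq B$ is nonempty and $\abs S\le\abs B/2$, then by maximality
\[
\phi\abs{L\cup S}/4<\rho_{G[B_p]}(L\cup S)\le\phi\abs L/4+\rho_{G[B]}(S).
\]
So $G[B]$ is a $\phi/4$-expander. Furthermore,
\[
\sum_{i=1}^p\rank A[N_i,B]\ge\rank A[R,B]\ge\rho_G(R\cup L)-\rho_{G[B_p]}(L)\ge\phi\abs R\ge2ma.
\]
Each term of the sum is at most $a$, and the terms smaller than $a/p$ add up to less than $a$. So at least $m$ terms are at least $a/p$. Keep $m$ such indices, renumber them $1,\dots,m$ in their original order, and let $X=\{x_1,\dots,x_m\}$.

The set $X$ has at most $n^{d\delta}$ traces. So each $N_i$ has a subset $C_i$, all of whose vertices have the same trace $y_i$, with
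\[
\rank A[C_i,B]\ge a/(pn^{d\delta})\ge g,\qquad\text{where }g=n^{1-20d\delta}.
\]
The vector $y_i$ is $1$ at $x_i$ and $0$ at $x_j$ for $j<i$. Hence (1) and (2) hold in the subgraph $J$ induced on $X\cup B\cup C_1\cup\dots\cup C_m$.

For (3), consider a cut of $J[B\cup C_i\cup C_j]$ that separates $C_i$ from $C_j$. If one side has at most $g/2$ vertices of $B$, then the cut-rank is at least $g/2$. Otherwise it is at least $\phi g/8$, by the expansion of $G[B]$. Both numbers are at least $n^{1-22d\delta}$.
\end{proof}

\begin{PROP}\label{prop:pattern}
If $2\le m\le n^\delta$, then $G$ contains a $K_m$-pattern.
\end{PROP}
\begin{proof}
Start with the graph given by Lemma~\ref{lem:sources} and with $Y=\emptyset$. For each pair $i<j$ in turn, we will add to $Y$ a vertex whose trace on $X$ is $y_i+y_j$. The sets $B,C_1,\dots,C_m$ shrink during this process. Each step will preserve (1), (2) and the traces on $X$ of the vertices already in $Y$. It will lower each connectivity in (3) by at most $s+2$, where $s=n^{1-25d\delta}$. As $m^2(s+2)\le n^{1-22d\delta}/2$, these connectivities always remain at least $n^{1-22d\delta}/2\ge n^{0.56}/2$.

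Consider the step for $i<j$. By Theorem~\ref{thm:menger}, local complementations at vertices of $B$ make $\rank A[C_i,C_j]\ge n^{0.56}/2$. They change no edge incident with $X$, because $X$ has no neighbors in $B$. They also preserve all the connectivities in (3).

Apply Lemma~\ref{lem:net} to the current graph, with the present $Y$ and $s$ and with $r=n^{26d\delta}$. There are at most $2n^{0.52}$ classes, which is less than the number of distinct rows of $A[C_i,C_j]$. So there are $u,u'\in C_i$ in one class and a vertex $v\in C_j$ adjacent to exactly one of them. The set $D=(N(u)\Delta N(u'))\setminus\{u,u'\}$ has fewer than $s$ vertices, includes $v$, and is disjoint from $X\cup Y$.

Perform the operation of Lemma~\ref{lem:twin} on $u$ and $u'$. The trace of $v$ becomes $y_i+y_j$, and the graph outside $D\cup\{u,u'\}$ is unchanged. Move $v$ to $Y$ and delete the other vertices of $D\cup\{u,u'\}$. This completes the step.

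At the end, identify the vertex added for $i<j$ with the edge $ij$ of $K_m$. Since the $y_i$ are linearly independent, the subgraph induced on $X\cup Y$ is a $K_m$-pattern.
\end{proof}

\subsection{A large pattern contains all small circle graphs.}
Tameness is not needed in this subsection. Let $G$ be a $K_m$-pattern with independent set $X$. We identify sets of edges of $K_m$ with vectors, and we regard $Q=A[E(K_m)]$ as a symmetric bilinear form on them.

\begin{LEM}\label{lem:fundamental}
Let $\Gamma$ be a subgraph of $K_m$ with a maximal forest $T$, and let $z_e$ be the fundamental cycle of $e\in E(\Gamma)\setminus T$. Let $Q'$ be obtained from $Q$ by changing its diagonal arbitrarily. Then $G$ has as a vertex-minor the graph obtained from the fundamental graph of $\Gamma$ by joining distinct $e,f\notin T$ whenever $Q'(z_e,z_f)=1$.
\end{LEM}
\begin{proof}
Let $X'\subseteq X$ index a row basis of $A[X,E(\Gamma)]$. Then $P=A[X',T]$ is square and nonsingular. Let $M$ represent $G[X'\cup E(\Gamma)]$, with $M[X']=0$ and $M[E(\Gamma)]=Q'[E(\Gamma)]$. For $U=X'\cup T$, we have
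\[
M[U]^{-1}=\begin{pmatrix}0&P\\P^T&Q'[T]\end{pmatrix}^{-1}=\begin{pmatrix}(P^{-1})^TQ'[T]P^{-1}&(P^{-1})^T\\P^{-1}&0\end{pmatrix}.
\]
So $(M*U)[T]=0$. For $e\notin T$, the column $(M*U)[T,\{e\}]=P^{-1}A[X',\{e\}]$ is the restriction of $z_e$ to $T$.

Let $w_e$ be the sum of the unit vector at $e$ and the vector $M[U]^{-1}M[U,\{e\}]$. Then $w_e+z_e$ is supported on $X'$. Since $M[X']=0$ and $A[X',E(\Gamma)]$ annihilates cycles,
\[
(M*U)_{ef}=w_e^TMw_f=Q'(z_e,z_f)\qquad\text{for }e,f\notin T.
\]
Now apply Lemma~\ref{lem:pivot} and delete $X'$.
\end{proof}

The next lemma is in the spirit of the divisible subdivisions of Alon and Krivelevich~\cite{AK}. We need a bound that is polynomial in the dimension of the group.

\begin{LEM}\label{lem:zero}
Let $\Gamma$ be a graph, let $L=1+\abs{V(\Gamma)}+3r\abs{E(\Gamma)}$, and let $N\ge(r+1)L$. For every labeling $\lambda:E(K_N)\to\F^r$, there is a subdivision of $\Gamma$ in $K_N$ in which the labels on every cycle sum to zero.
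\end{LEM}
\begin{proof}
Extend $\lambda$ linearly. For a vertex set $W$, let $\Lambda(W)$ be the span of the labels of the triangles in $W$. Starting with all vertices, repeatedly delete at most $L$ vertices as long as this can decrease $\Lambda(W)$. This happens at most $r$ times. We obtain $W$ with $\abs W\ge L$ such that $\Lambda=\Lambda(W)$ is unchanged by the deletion of any set of at most $L$ vertices.

Fix $o\in W$. For distinct $u,v\in W\setminus\{o\}$, let $\lambda'(uv)=\lambda(uv)+\lambda(ou)+\lambda(ov)$, which lies in $\Lambda$. The labelings $\lambda$ and $\lambda'$ agree on the cycles in $W\setminus\{o\}$. Choose the branch vertices in $W\setminus\{o\}$.

For each edge of $\Gamma$, greedily choose disjoint triangles on unused vertices of $W\setminus\{o\}$ whose labels form a basis of $\Lambda$. Join the two branch vertices by a path that uses one edge of each of these triangles and no other vertices. Replacing such an edge by the other two edges of its triangle adds the label of the triangle to the $\lambda'$-label of the path. So suitable replacements make this label zero. At most $L$ vertices are used in total.
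\end{proof}

\begin{PROP}\label{prop:circle}
There is an absolute constant $c_4\ge1$ such that, for all $k\ge2$ and $m\ge c_4k^8$, every $K_m$-pattern contains every circle graph $H$ on at most $k$ vertices.
\end{PROP}
\begin{proof}
By adding isolated vertices, we may assume that $V(H)=\{1,\dots,k\}$. Let $\Gamma$ be given by Lemma~\ref{lem:planar}. Put $r=k^2$ and $p=\binom k2$, and define $L$ as in Lemma~\ref{lem:zero}. Choose $p$ disjoint sets $W_{ij}\subseteq V(K_m)$, for $1\le i<j\le k$, each of size $6r+(r+1)L=O(k^6)$.

A \emph{link of order $q$} consists of $2q$ vertex-disjoint triangles $S_1,\dots,S_q,T_1,\dots,T_q$ of $K_m$ such that the matrix $(Q(S_\alpha,T_\beta))_{\alpha,\beta}$ is nonsingular.

\medskip\noindent\emph{Case 1: every $W_{ij}$ includes a link of order $r$.}
Assign the triangles $S_\alpha$ of the link in $W_{ij}$ to $i$, and its triangles $T_\beta$ to $j$. For each $i$, take a cycle that uses one edge of each triangle assigned to $i$ and no other vertices. Obtain $Z_i$ by adding to this cycle each of those triangles independently with probability $1/2$. Then $Z_1,\dots,Z_k$ are vertex-disjoint cycles.

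Let $\Pi$ be a nonempty set of pairs and let $ij\in\Pi$. Fix all random choices outside $W_{ij}$. Then $\sum_{i'j'\in\Pi}Q(Z_{i'},Z_{j'})$ is a nonsingular bilinear form in two uniform vectors from $\F^r$, plus an affine function. Hence
\[
\Bigl\lvert\E(-1)^{\sum_{i'j'\in\Pi}Q(Z_{i'},Z_{j'})}\Bigr\rvert\le2^{-r}.
\]
By Fourier inversion, the probability that $Q(Z_i,Z_j)=A(H)_{ij}$ for all $i<j$ is at least $2^{-p}(1-(2^p-1)2^{-r})>0$. Fix such cycles and apply Lemma~\ref{lem:fundamental} to their union. The $k$ edges outside the forest induce a copy of $H$.

\medskip\noindent\emph{Case 2: some $W_{ij}$ includes no link of order $r$.}
Choose in this set a link $S_1,\dots,S_q,T_1,\dots,T_q$ with $0\le q<r$ and $q$ maximum. Let $W$ be the set of its unused vertices, and put $\lambda(e)=(Q(e,T_\beta))_{\beta\le q}$, padded with zeros to a vector in $\F^r$.

Two disjoint triangles $S,T$ in $W$ do not extend the link. So, if $P$ is the matrix of the link, then
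\[
Q(S,T)=\sum_{\alpha,\beta}Q(S,T_\beta)\,(P^{-1})_{\beta\alpha}\,Q(S_\alpha,T).
\]
Every cycle is a sum of triangles on its own vertices. Therefore the same identity holds for any two vertex-disjoint cycles $S,T$ in $W$. In particular, $Q(S,T)=0$ for such cycles if $\lambda(S)=0$.

Let $\Gamma'$ be a subdivision of $\Gamma$ in $W$ given by Lemma~\ref{lem:zero}. Since $\Gamma$ is cubic and $3$-connected, two distinct facial cycles $f,f'$ of $\Gamma'$ are either vertex-disjoint or share exactly one subdivided edge. In the first case $Q(f,f')=0$. In the second case, if $Q(f,f')=1$, change the diagonal entry of $Q$ at one common edge. That edge lies on no other facial cycle. So the resulting form $Q'$ satisfies $Q'(f,f')=0$ for all $f\ne f'$.

The sum of all facial cycles, including the outer one, is zero. Hence also $Q'(f,f)=\sum_{f'\ne f}Q'(f,f')=0$. Facial cycles span the cycle space of $\Gamma'$, so $Q'$ vanishes on that space. By Lemma~\ref{lem:fundamental}, a fundamental graph of $\Gamma'$ is a vertex-minor of $G$. By Lemma~\ref{lem:planar}, it contains $H$.
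\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $k=\max(2^h,\abs{V(H)})$, and let $G$ be a graph that does not contain $F$. By Theorem~\ref{thm:traces}, $G$ is $k$-tame. Put $\delta=1/(50d^2)$ and $m=\lceil c_4k^8\rceil$. Let $k'$ be the larger of $m^{1/\delta}$ and the absolute lower bound on $n$ needed for Proposition~\ref{prop:pattern}.

Suppose that $\rw(G)>(k')^{c_3}$. Since $G$ is $k'$-tame, Proposition~\ref{prop:expander} gives a vertex-minor on $n\ge k'$ vertices that is an $n^{-\delta}$-expander. This vertex-minor is $k$-tame, and $k\le m\le n^\delta$. It contains a $K_m$-pattern by Proposition~\ref{prop:pattern}, and so it contains $H$ by Proposition~\ref{prop:circle}. As $k\ge2$, we have $(k')^{c_3}\le k^c$ for an absolute constant $c$.
\end{proof}

\section{Grids and vertex-minor Ramsey numbers}\label{sec:cor}

The $k\times k$ \emph{comparability grid} has vertex set $\{1,\dots,k\}^2$, and two distinct vertices are adjacent when they are comparable coordinatewise. It is a circle graph~\cite{GKMW}. Let $c$ be the constant of Theorem~\ref{thm:main}, which we take to be an integer.

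\begin{COR}
Let $\mathcal C$ be a vertex-minor-closed class that omits a graph on $h$ vertices. Every graph in $\mathcal C$ of rank-width greater than $2^{ch}k^{2c}$ contains the $k\times k$ comparability grid.
\end{COR}
\begin{proof}
Apply Theorem~\ref{thm:main} to the omitted graph and the comparability grid.
\end{proof}

\begin{COR}\label{cor:exp}
Let $H$ be a circle graph on $h$ vertices. Every graph of rank-width greater than $2^{ch}$ contains $H$.
\end{COR}
\begin{proof}
Apply Theorem~\ref{thm:main} with $F=H$.
\end{proof}

The \emph{vertex-minor Ramsey number} $R_{\mathrm{vm}}(h)$ is the least $n$ such that every graph on $n$ vertices contains the edgeless graph on $h$ vertices. Ascoli et al.~\cite{AFFMP} proved that $\Omega(h^2)\le R_{\mathrm{vm}}(h)\le2^h-1$. The next proposition relates this number to the exponential term in Theorem~\ref{thm:main}.

\begin{PROP}
Let $r$ be a positive integer such that every graph of rank-width greater than $r$ contains the edgeless graph on $h$ vertices. Then $R_{\mathrm{vm}}(h)\le2rh$.
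\end{PROP}
\begin{proof}
It suffices to consider a graph on $2rh$ vertices of rank-width at most $r$. Any graph with more than $2r$ vertices and rank-width at most $r$ has a set $S$ with $r<\abs S\le2r$ and $\rho(S)\le r$. Indeed, root a rank-decomposition of width at most $r$ at a leaf, and take a minimal subtree with more than $r$ leaves.

H\o yer, Mhalla and Perdrix~\cite{HMP} showed that if $\rho(S)<\abs S$, then some locally equivalent graph has a vertex of degree less than $\abs S$. Keep such a vertex, delete its neighbors, and continue in the rest of the graph. Each round uses at most $2r$ vertices. After $h-1$ rounds, we have $h-1$ isolated vertices and at least one further vertex.
\end{proof}

Edgeless graphs are circle graphs. So replacing $2^{ch}$ in Corollary~\ref{cor:exp} by $2^{o(h)}$ would give $R_{\mathrm{vm}}(h)\le2^{o(h)}$, and replacing it by a polynomial would prove the conjecture of~\cite{AFFMP}. We leave these questions open.

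\end{document}
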